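\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\Tei}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ddb}{\partial\bar\partial}

\title[Bergman metric]{The Bergman metric on Teichm\"uller space is not K\"ahler--Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau asked whether a bounded pseudoconvex domain with K\"ahler--Einstein Bergman metric must be homogeneous. We settle this question for the Teichm\"uller spaces $\Tei_{g,n}$. In every dimension $d\geq 2$ the Bergman metric is not Einstein, and its scalar curvature oscillates by at least a universal constant times $d$. Along staircase surfaces with cylinders of modulus about $t$, the logarithm of the ratio of the two volume forms is $t^{1-\sqrt5+o(1)}$.
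\end{abstract}

\maketitle

\section{Introduction}

Write $\Tei_{g,n}$ for the Teichm\"uller space of genus $g$ surfaces with $n$ marked points, $\M_{g,n}$ for the moduli space (the points being labelled), and $d=3g-3+n$ for their complex dimension. The space $\Tei_{g,n}$ is biholomorphic to a bounded pseudoconvex domain \cite{BE}. It therefore carries four classical metrics that depend only on its complex structure. Those of Kobayashi and Carath\'eodory are Finsler metrics. The other two are K\"ahler, and they are the subject of this paper.

Let $K$ be the Bergman kernel on the diagonal. The \emph{Bergman metric} is
$$b=\ddb\log K=\big(\partial_j\bar\partial_k\log K\big).$$
It is complete on $\Tei_{g,n}$, by results of Earle \cite{Earle} and Hahn \cite{Hahn}. The \emph{K\"ahler--Einstein metric} of Cheng--Yau \cite{CY} and Mok--Yau \cite{MY} is the unique complete K\"ahler metric $h$ with
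$$\Ric(h):=-\ddb\log\det h=-h.$$
We normalize its volume form as $V=(2\pi)^{-d}\det h$. On a polydisk, $b=h$ and $K=V$.

The four metrics on Teichm\"uller space are bi-Lipschitz equivalent, by work of Liu--Sun--Yau \cite{LSY}, Chen \cite{Chen} and Yeung \cite{Yeung}. It is a finer problem to decide whether two of them are equal. For the Finsler pair, Markovic \cite{Markovic} showed that they are not. The Teichm\"uller disks on which they agree were then studied by Gekhtman--Markovic \cite{GM}, Lin--Su \cite{LS} and Apisa--Aygun--Novikov--Zimmer \cite{AANZ}, and Lin--Markovic \cite{LM} extended Markovic's theorem to all but seven Teichm\"uller spaces of dimension at least two.

For the K\"ahler pair, the problem goes back to Yau \cite[p.~679]{YauProblems}.

\begin{Question}[Yau]\label{q:yau}
If the Bergman metric of a bounded pseudoconvex domain coincides with its K\"ahler--Einstein metric, must the domain be homogeneous?
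\end{Question}

The answer is yes for smooth strongly pseudoconvex domains (Fu--Wong \cite{FW}, Nemirovski--Shafikov \cite{NS}, Huang--Xiao \cite{HX}), for domains of finite type in $\C^2$ (Savale--Xiao \cite{SX}), and for domains with real analytic boundary (Hsiao--Huang--Li \cite{HHL}). It is also yes for smooth Reinhardt domains \cite{Yuan} and for a family of Hartogs domains \cite{Mossa}. The weaker hypothesis of constant scalar curvature is treated in \cite{LL,EG}. These works use a strongly pseudoconvex boundary point or a formula for the kernel. No formula is known for Teichm\"uller space, and by Gupta--Seshadri \cite{GS} its bounded realizations have no locally strictly convex boundary point.

When $d\geq2$, the automorphism group of $\Tei_{g,n}$ is discrete \cite{Royden,EK}. A positive answer to Question \ref{q:yau} thus predicts that $b\neq h$. To our knowledge this had not been decided for any such $(g,n)$. We prove it for all of them.

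\begin{Theorem}\label{thm:main}
The Bergman metric of $\Tei_{g,n}$ is K\"ahler--Einstein if and only if $d\leq 1$.
\end{Theorem}

The failure is uniform in the topology. Let $s=\sum b^{j\bar k}\Ric(b)_{j\bar k}$ be the scalar curvature, so that $s/d$ is the mean eigenvalue of the Ricci tensor.

\begin{Theorem}\label{thm:scalar}
There is a universal constant $\delta>0$ such that, whenever $d\geq2$,
$$\sup_{\Tei_{g,n}}s-\inf_{\Tei_{g,n}}s\ \geq\ \delta\, d.$$
Moreover, $s$ is not constant on any nonempty open subset of $\Tei_{g,n}$.
\end{Theorem}

The proof has two steps. Define the Bergman invariant $J$ and the normalized scalar curvature $\sigma$ by
$$J=\frac{\det b}{(2\pi)^dK},\qquad \sigma=s+d.$$
Both are functions on $\M_{g,n}$. For $d\leq1$ we have $J=1$ and $\sigma=0$ (by convention if $d=0$). In Section \ref{sec:reduction} we prove

\begin{Theorem}\label{thm:boundary}
The functions $J$ and $\sigma$ extend continuously to the Deligne--Mumford compactification $\overline{\M}_{g,n}$. If $Y$ is a stable curve, and $Y_1,\dots,Y_m$ are the punctured surfaces obtained by removing its nodes, then
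$$J(Y)=\prod_l J(Y_l),\qquad \sigma(Y)=\sum_l\sigma(Y_l).$$
\end{Theorem}

This reduces the problem to the sphere with five marked points. The second step is a computation on the staircase surfaces of Lin and Su \cite{LS}. Each such surface $\phi$ has $d$ horizontal cylinders, and deforming them separately gives a Teichm\"uller polydisk $\mathcal E^\phi:\HP^d\to\Tei_{0,n}$. In Section \ref{sec:staircase} we prove

\begin{Theorem}\label{thm:staircase}
Let $n\geq5$, let $\phi$ be a staircase surface with $n$ marked points, and fix $L\geq1$. Then, as $t\to\infty$,
$$\log\frac{V}{K}\big(\mathcal E^\phi(\zeta)\big)=t^{\,1-\sqrt5+o(1)},$$
uniformly for $\zeta\in\HP^d$ with $t\leq\im\zeta_j\leq Lt$ for all $j$. In particular $V>K$ at these points when $t$ is large.
\end{Theorem}

Here is the idea of the proof. Cross-ratios give a local biholomorphism $\Tei_{0,n}\to\HP^d$ which is linear on the staircase polydisk, up to a bounded error. We compare both $K$ and $V$ with the volume form of $\HP^d$. For the Bergman kernel, a Laplace transform shows that the relative error is $O(t^{-2}\log t)$. For $V$, the error solves a Monge--Amp\`ere equation, and this forces it to have order $t^{-2\alpha}$, where $\alpha^2+\alpha=1$. Since $2\alpha=\sqrt5-1<2$, the two errors cannot cancel.

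\begin{Remark}
The idea of looking for a forbidden term at a degeneration is taken from Markovic \cite{Markovic} and Lin--Su \cite{LS}. They test the equality of two invariant metrics on the polydisk of an $L$-shaped or staircase surface, where the relevant holomorphic function is linear. At a degenerate end of the polydisk they find a term of order $\epsilon^2/\log(1/\epsilon)$, which that equality forbids. We work at the opposite end, where the cylinders are long, and the forbidden term is $(\log(1/\epsilon))^{1-\sqrt5+o(1)}$, with $\epsilon$ the size of the cross-ratios. We use neither their Schwarz--Christoffel expansions nor the classification of orbit closures.
\end{Remark}

\begin{Remark}
Theorem \ref{thm:boundary} is an analogue for the Bergman kernel of Minsky's product regions theorem \cite{Minsky}. Its last step is the usual scaling argument, as in \cite{KY}. A reduction to $\Tei_{0,5}$ for the Carath\'eodory metric appears in \cite{LM}, and Hu--Miyachi \cite{HM} have already used the Green function to estimate $K$ on Teichm\"uller space. Logarithmic terms in K\"ahler--Einstein metrics near a divisor were found by Rochon--Zhang \cite{RZ}.
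\end{Remark}

\section{Invariant volume forms and Teichm\"uller polydisks}

This section collects the general facts that we need. We regard $K$ and $V$ as volume forms, and write them as densities in holomorphic coordinates.

\subsection{The two volume forms}
Bergman kernels are multiplicative under products and decrease when the domain is enlarged. If bounded domains $\Omega_\nu$ increase to a bounded domain $\Omega$, then $K_{\Omega_\nu}\to K_\Omega$ \cite{Ramadanov}. The definition of $J$ gives $\Ric(b)=-b-\ddb\log J$. Writing $\Delta_b=\sum b^{j\bar k}\partial_j\bar\partial_k$, we get
\begin{equation}\label{eq:sigma}
\sigma=-\Delta_b\log J.
\end{equation}
Under products, $J$ is multiplicative and $\sigma$ is additive.

The Einstein equation says that $h=\ddb\log V$. We shall use the Schwarz lemma for volume forms \cite{YauSchwarz,MY}. It states that if $f:\Omega\to\Omega'$ is a holomorphic map between manifolds of the same dimension, each with a complete K\"ahler metric satisfying $\Ric(h)=-h$, then
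\begin{equation}\label{eq:schwarz}
f^*V_{\Omega'}\leq V_\Omega.
\end{equation}

On the product $\HP^d$ of upper half-planes we use coordinates $z_j$ and put $y_j=\im z_j$. There the two volume forms, the two metrics and the Laplacian are
$$K_0=\prod_j\frac1{4\pi y_j^2},\qquad h_0=\operatorname{diag}\Big(\frac1{2y_j^2}\Big),\qquad \Delta_0=\sum_j2y_j^2\,\partial_j\bar\partial_j.$$
On functions of $y$ alone, $\Delta_0=\frac12\sum y_j^2\,\partial^2/\partial y_j^2$.

\subsection{Lower bounds for the Bergman kernel}
The next inequality is due to B\l ocki \cite{Blocki}. We recall the proof of Berndtsson--Lempert \cite{BL}.

\begin{Lemma}\label{lem:BL}
Let $\Omega\subset\C^d$ be a bounded pseudoconvex domain and let $p\in\Omega$. Let $G<0$ be plurisubharmonic on $\Omega$, with $G(z)\leq\log|z-p|+C$ near $p$. For $a<0$ let $\Omega_a$ be the component of $\{G<a\}$ containing $p$. Then
$$K_\Omega(p)\geq e^{2da}K_{\Omega_a}(p).$$
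\end{Lemma}

\begin{proof}
The set $\{(w,z)\in\C\times\Omega: G(z)<\re w<0\}$ is pseudoconvex. By Berndtsson's theorem \cite{Berndtsson}, the logarithm of the Bergman kernel of its slices is plurisubharmonic. Hence $2da+\log K_{\Omega_a}(p)$ is convex in $a$. It is bounded above as $a\to-\infty$, because $\Omega_a$ contains a ball about $p$ of radius $ce^a$. So it is nondecreasing. Now let $a\to0$.
\end{proof}

Let $d_\Tei$ be the Teichm\"uller distance, that is, one half of the logarithm of the extremal dilatation. Let $B(X,R)$ be its open balls.

\begin{Lemma}\label{lem:lower}
The following hold on $\Tei=\Tei_{g,n}$.
\begin{enumerate}
\item $K_\Tei(X)\geq(\tanh R)^{2d}K_{B(X,R)}(X)$ for all $X\in\Tei$ and $R>0$.
\item If $F:\Tei\to\HP^d$ is a local biholomorphism, then $K_\Tei\geq F^*K_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Krushkal's theorem \cite{Krushkal} (see also \cite{Miyachi}), $G=\log\tanh d_\Tei(X,\cdot)$ is the pluricomplex Green function with pole at $X$. Apply Lemma \ref{lem:BL} with $a=\log\tanh R$.

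(2) Fix $X$. Choose M\"obius maps $A_j:\HP\to\D$ with $A_j(F_j(X))=0$, and take $G=\max_j\log|A_j\circ F_j|$. For very negative $a$, the map $(A_j\circ F_j)_j$ sends $\Omega_a$ biholomorphically onto the polydisk of radius $e^a$. Thus $e^{2da}K_{\Omega_a}(X)=F^*K_0(X)$.
\end{proof}

\subsection{Teichm\"uller polydisks}
Let $\phi$ be a Jenkins--Strebel differential with horizontal cylinders $\Pi_1,\dots,\Pi_k$. Let $m_j$ be the modulus of $\Pi_j$, that is, its height divided by its circumference. For $\zeta\in\HP^k$, apply to $\Pi_j$ the real linear map that fixes $1$ and sends $i$ to $\zeta_j$. The resulting marked surface $\mathcal E^\phi(\zeta)$ depends holomorphically on $\zeta$; see \cite[Section 4]{Markovic}. Its $j$-th cylinder has modulus $m_j\im\zeta_j$. Adding $1/m_j$ to $\zeta_j$ changes only the marking, by a Dehn twist in $\Pi_j$. The restriction of $\mathcal E^\phi$ to the diagonal is the Teichm\"uller disk of $\phi$.

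\section{Reduction to five marked points}\label{sec:reduction}

\subsection{Coordinates near a boundary stratum}
Let $\Gamma=\{\gamma_1,\dots,\gamma_k\}$ be a multicurve, and let $\Tei_\Gamma$ be the product of the Teichm\"uller spaces of its complementary components. Add to $\Tei=\Tei_{g,n}$ the marked noded surfaces obtained by pinching subsets of $\Gamma$, and divide by the group $\Z^k$ generated by the Dehn twists about the $\gamma_j$. Call the result $\mathcal Q_\Gamma$. We use the following standard facts; see Hubbard--Koch \cite{HK}.

\begin{itemize}
\item $\mathcal Q_\Gamma$ is a complex manifold of dimension $d$. The loci $D_j$ where $\gamma_j$ is pinched are smooth hypersurfaces that cross normally, and $\bigcap D_j=\Tei_\Gamma$. The natural map $\mathcal Q_\Gamma\to\overline\M_{g,n}$ is continuous and open.
\item Put $D=\bigcup D_j$. Then $\Tei\to\mathcal Q_\Gamma\setminus D$ is a holomorphic $\Z^k$-covering, and a small loop around $D_j$ corresponds to the twist about $\gamma_j$.
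\item Fenchel--Nielsen coordinates for a pants decomposition containing $\Gamma$ give a homeomorphism $\mathcal Q_\Gamma\cong\C^k\times(\R_+\times\R)^{d-k}$. The length and twist of $\gamma_j$ serve as polar coordinates on the $j$-th factor $\C$.
\end{itemize}

We need coordinates over large subsets of $\Tei_\Gamma$. This closed submanifold is a contractible pseudoconvex domain in $\C^{d-k}$. By Siu's theorem \cite{Siu} it has a Stein neighborhood $N$ in $\mathcal Q_\Gamma$. The line bundles $\mathcal O(-D_j)$ are trivial over $\Tei_\Gamma$. By Cartan's Theorem B, trivializing sections extend to functions $q_j$ on $N$ that vanish on $D_j$. The coordinate functions of $\Tei_\Gamma$ extend in the same way to a map $\pi$. After shrinking $N$, we obtain a local biholomorphism
$$(q,\pi):N\to\D^k\times\Tei_\Gamma$$
which is the identity on $\Tei_\Gamma$ and satisfies $D_j\cap N=\{q_j=0\}$.

Let $U\subset\Tei_\Gamma$ be a product of Teichm\"uller balls. It is contractible and relatively compact. So there is $c=c(U)>0$ such that $(q,\pi)$ maps a neighborhood $N_U$ of $U$ biholomorphically onto $\{|q_j|<e^{-2\pi c}\text{ for all }j\}\times U$. Writing $q_j=e^{2\pi iz_j}$, we identify the full preimage of $N_U\setminus D$ in $\Tei$ with
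$$\mathcal W(U)=\{z\in\HP^k: y_j>c\text{ for all }j\}\times U.$$
Thus $\mathcal W(U)$ is an open subset of both $\Tei$ and $\HP^k\times\Tei_\Gamma$.

Let $K_\Gamma$ be the Bergman kernel of $\HP^k\times\Tei_\Gamma$. Both $K_\Tei$ and $K_\Gamma$ are $\Z^k$-invariant, so their ratio $\rho=K_\Tei/K_\Gamma$ is a function on $N\setminus D$.

\subsection{The Bergman kernel near a boundary stratum}

\begin{Proposition}\label{prop:ratio}
Let $X_\nu\in\Tei$ be a sequence whose image in $\mathcal Q_\Gamma$ converges to a point $Y\in\Tei_\Gamma$. Then $\rho(X_\nu)\to1$.
\end{Proposition}

\begin{proof}
Take $U$ containing $Y$. For large $\nu$ we have $X_\nu\in\mathcal W(U)$, and all $y_j(X_\nu)$ tend to infinity. Since $K_\Tei\leq K_{\mathcal W(U)}$,
$$\rho(X_\nu)\leq\prod_j\Big(\frac{y_j}{y_j-c}\Big)^2\cdot\frac{K_U}{K_{\Tei_\Gamma}}(\pi(X_\nu))\longrightarrow\frac{K_U}{K_{\Tei_\Gamma}}(Y).$$
Letting $U$ increase to $\Tei_\Gamma$ gives $\limsup\rho(X_\nu)\leq1$.

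Now fix $R>0$. We claim that there is a $U$ with $B(X_\nu,R)\subset\mathcal W(U)$ for all large $\nu$. Complete $\Gamma$ to a pants decomposition by curves $\alpha_l$. For each $l$ choose a curve $\beta_l$ that crosses $\alpha_l$ and misses the other pants curves. The hyperbolic lengths of $\alpha_l$ and $\beta_l$ on $X_\nu$ are bounded, and those of the $\gamma_j$ tend to zero.

By Wolpert's inequality \cite{Wolpert}, lengths on $B(X_\nu,R)$ are at most $e^{2R}$ times the lengths on $X_\nu$. So on these balls the lengths of the $\gamma_j$ tend to zero uniformly, while those of $\alpha_l$ and $\beta_l$ stay bounded. The bound for $\beta_l$ keeps the length of $\alpha_l$ away from zero, by the collar lemma, and it bounds the twist along $\alpha_l$. Hence there is a compact set $C\subset\Tei_\Gamma$ such that the images of the balls eventually lie in any given neighborhood of $C$ in $\mathcal Q_\Gamma$. Any $U\supset C$ proves the claim.

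For large $\nu$ we may therefore regard $B(X_\nu,R)$ as a subdomain of $\HP^k\times\Tei_\Gamma$. Lemma \ref{lem:lower}(1) gives
$$K_\Tei(X_\nu)\geq(\tanh R)^{2d}K_{B(X_\nu,R)}(X_\nu)\geq(\tanh R)^{2d}K_\Gamma(X_\nu).$$
As $R$ is arbitrary, $\liminf\rho(X_\nu)\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
It suffices to compute the limits of $J$ and $\sigma$ along a sequence in $\M_{g,n}$ that converges to a boundary point. Such a sequence lifts to a sequence $X_\nu$ as in Proposition \ref{prop:ratio}, for a suitable $\Gamma$ and $Y$. Fix $U$ containing $Y$, and write $X_\nu=(z^\nu,Y^\nu)\in\mathcal W(U)$.

Let $A_\nu$ be the automorphism of $\HP^k\times\Tei_\Gamma$ that acts by
$$z_j\mapsto\re z_j^\nu+(\im z_j^\nu)\,z_j$$
and is the identity on the last factor. Put $P=\{y_j>1/2\text{ for all }j\}\times U$. For large $\nu$ we have $A_\nu(P)\subset\mathcal W(U)\subset\Tei$. Let $K_\nu(p,p')$ be the pullback to $P$ of the two-point Bergman kernel of $\Tei$. Then
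$$|K_\nu(p,p')|^2\leq K_\nu(p,p)K_\nu(p',p')\leq K_P(p)K_P(p'),$$
so the $K_\nu$ form a normal family of holomorphic functions of $(p,\overline{p'})$.

For fixed $p\in P$, the image of $A_\nu(p)$ in $\mathcal Q_\Gamma$ converges to a point of $\Tei_\Gamma$. By Proposition \ref{prop:ratio},
$$K_\nu(p,p)=\rho(A_\nu(p))\,K_\Gamma(p)\longrightarrow K_\Gamma(p).$$
A holomorphic function of $(p,\overline{p'})$ is determined by its values on the diagonal. Hence $K_\nu$ converges to the kernel of $\HP^k\times\Tei_\Gamma$, locally uniformly with all derivatives.

Finally, $X_\nu=A_\nu(i,\dots,i,Y^\nu)$ and $Y^\nu\to Y$. So $J(X_\nu)$ and $\sigma(X_\nu)$ converge to the corresponding invariants of $\HP^k\times\Tei_\Gamma$ at $(i,\dots,i,Y)$. These are the product and the sum in the statement.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:scalar}}
In this subsection we take Theorem \ref{thm:staircase} for granted. Its proof, in Section \ref{sec:staircase}, does not use the present section.

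\begin{Proposition}\label{prop:five}
The function $\sigma$ is not constant on $\Tei_{0,5}$.
\end{Proposition}

\begin{proof}
The components of a singular stable curve in $\overline\M_{0,5}$ are spheres with three or four punctures. By Theorem \ref{thm:boundary}, $\sigma$ and $\log J$ are continuous on the compact space $\overline\M_{0,5}$ and vanish on its boundary.

Suppose that $\sigma$ is constant. Then $\sigma=0$, and by \eqref{eq:sigma} the function $\log J$ is harmonic on the manifold $\M_{0,5}$. The maximum principle gives $J=1$. Hence $\Ric(b)=-b$. Since $b$ is complete, it equals $h$. Therefore $V=JK=K$ everywhere, which contradicts Theorem \ref{thm:staircase}.
\end{proof}

Let $\delta_0>0$ be the oscillation of $\sigma$ on $\Tei_{0,5}$. Assume $d\geq2$, and put $\chi=2g-2+n$. The only cases with $\chi\leq2$ are $\Tei_{1,2}\cong\Tei_{0,5}$ and $\Tei_{2,0}\cong\Tei_{0,6}$. So we may assume $\chi\geq3$.

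Cutting the surface along $g$ curves produces a sphere with $\chi+2$ holes, which is a chain of $\chi$ pairs of pants. Group consecutive pants in threes. This gives a multicurve whose complement consists of $m=\lfloor\chi/3\rfloor$ spheres with five holes and at most two pairs of pants. By Theorem \ref{thm:boundary}, the number $m\,\sigma(Y)$ lies in the closure of $\sigma(\Tei_{g,n})$ for every $Y\in\Tei_{0,5}$. The oscillation of $s=\sigma-d$ is thus at least $m\delta_0$. Since $d\leq3\chi/2$ and $\chi\leq5m$, we may take $\delta=2\delta_0/15$.

The function $s$ is real analytic and $\Tei_{g,n}$ is connected, so $s$ is not constant on any nonempty open set. This proves Theorem \ref{thm:scalar}. Theorem \ref{thm:main} follows, because Einstein metrics have constant scalar curvature and $\Tei_{g,n}$ is a point or a disk when $d\leq1$. \qed

\begin{Remark}
For $d\geq2$ the Bergman metric is not even extremal in the sense of Calabi. Otherwise the Hamiltonian vector field of $s$ would be a nonzero holomorphic Killing field. It would be complete because $b$ is complete, and the automorphism group of $\Tei_{g,n}$ would not be discrete.
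\end{Remark}

\section{Staircase surfaces}\label{sec:staircase}

In this section $g=0$, $d=n-3\geq2$ and $\Tei=\Tei_{0,n}$. Stack $d$ rectangles with their left sides aligned and with widths strictly increasing from top to bottom. The resulting polygon has $d+3$ corners of angle $\pi/2$. Its double, marked at these corners and equipped with the quadratic differential $\phi$ induced by $dz^2$, is a \emph{staircase surface} \cite{LS}. The rectangles double to cylinders $\Pi_1,\dots,\Pi_d$. We label the marked points $p_0,\dots,p_{d+2}$ from top to bottom, so that $\Pi_j$ separates $p_0,\dots,p_j$ from the others.

On any sphere with these labels, normalize $p_0=0$ and $p_{d+2}=\infty$, and put
$$x_j=p_j/p_{j+1}\qquad(1\leq j\leq d).$$
With $\M_{0,4}=\C\setminus\{0,1\}$, these cross-ratios identify $\M_{0,n}$ with the open set
\begin{equation}\label{eq:moduli}
\big\{x\in(\M_{0,4})^d:\ x_ix_{i+1}\cdots x_j\neq1\text{ for all }i<j\big\}.
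\end{equation}
The universal cover of this set is $\Tei$. The universal cover of $\M_{0,4}$ is given by the modular function
\begin{equation}\label{eq:lambda}
\lambda(z)=16q\prod_{l\geq1}\Big(\frac{1+q^{2l}}{1+q^{2l-1}}\Big)^8,\qquad q=e^{\pi iz}.
\end{equation}
Let $\Lambda=(\lambda,\dots,\lambda):\HP^d\to(\M_{0,4})^d$. The inclusion \eqref{eq:moduli} lifts to a local biholomorphism $F:\Tei\to\HP^d$.

The forms $K$ and $V$ descend to $\M_{0,n}$, and $K_0$ descends to $(\M_{0,4})^d$. So we can define functions on $\M_{0,n}$ by
$$u=\log\frac V{K_0},\qquad v=\log\frac K{K_0}.$$
We also regard them as functions on $\Lambda^{-1}(\M_{0,n})\subset\HP^d$, where they have period $2$ in each variable. Our task is to estimate $u-v$.

We first show that the $y_j$ are linear on the staircase polydisk up to a bounded error.

\begin{Lemma}\label{lem:linear}
There are nonzero linear forms $\ell_1,\dots,\ell_d$ on $\R^d$ with nonnegative coefficients and the following property. When all $\im\zeta_l$ are large, the point of $\M_{0,n}$ underlying $\mathcal E^\phi(\zeta)$ equals $\Lambda(z)$ for some $z$ with
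$$y_j=\ell_j(\im\zeta)+O(1).$$
\end{Lemma}

\begin{proof}
Dehn twists do not change the cross-ratios. So $x_j\circ\mathcal E^\phi$ is a nowhere vanishing holomorphic function of the variables $w_l=e^{2\pi im_l\zeta_l}\in\D\setminus\{0\}$. After a rescaling of the sphere, the $j$-th cylinder is an annulus of modulus $m_j\im\zeta_j$ that separates $\{0,x_j\}$ from $\{1,\infty\}$. Teichm\"uller's estimate for such annuli \cite[Chapter 4]{Ahlfors} gives
$$|w_j|^{-1}=e^{2\pi m_j\im\zeta_j}\leq16\big(1+|x_j|^{-1}\big).$$
Hence $x_j\to0$ as $w\to0$, and $x_j$ extends holomorphically to a neighborhood of $w=0$. Its zeros lie on the coordinate hyperplanes, so it is a unit times a nonconstant monomial in $w$. By \eqref{eq:lambda}, $x_j=\lambda(z_j)$ for some $z_j$ with $\pi y_j=-\log|x_j|+O(1)$.
\end{proof}

Next we record the differential inequalities for $u$. We have
\begin{equation}\label{eq:MA}
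h=h_0+\ddb u,\qquad\frac{\det h}{\det h_0}=e^u.
\end{equation}
Let $\mu_1,\dots,\mu_d>0$ be the eigenvalues of $h$ relative to $h_0$. Then $u=\sum\log\mu_j$, $\Delta_0u=\sum(\mu_j-1)$ and $\Delta_hu=\sum(1-1/\mu_j)$. Consequently
\begin{equation}\label{eq:ineq}
\Delta_hu\leq u\leq\Delta_0u.
\end{equation}

\begin{Lemma}\label{lem:positive}
We have $v\geq0$ and $u>0$ everywhere.
\end{Lemma}

\begin{proof}
Applying Lemma \ref{lem:lower}(2) and \eqref{eq:schwarz} to $F$ gives $v\geq0$ and $u\geq0$. Suppose that $u$ vanishes somewhere. By \eqref{eq:ineq} and the strong maximum principle, it vanishes identically. Then $h=F^*h_0$, so $F$ is a local isometry from a complete manifold, and it is onto. But $F$ omits every point with $\lambda(z_1)\lambda(z_2)=1$.
\end{proof}

\subsection*{Convention}
Below, $C$ denotes a positive constant that does not depend on the point $z$. We put
$$\alpha=\frac{\sqrt5-1}2,\qquad\text{so that}\quad\alpha^2+\alpha=1.$$

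\subsection{A tube domain in Teichm\"uller space}
Consider the convex set and the tube
$$B=\{y\in\R_+^d:\ y_iy_j>4\text{ for all }i\neq j\},\qquad W=\R^d+iB.$$

\begin{Lemma}\label{lem:tube}
We have $\Lambda(W)\subset\M_{0,n}$, and $\Lambda|_W$ lifts to an open holomorphic embedding $W\to\Tei$.
\end{Lemma}

\begin{proof}
For $y>0$,
$$-\sum_{l\geq1}\log(1-e^{-\pi ly})=\sum_{k\geq1}\frac1{k(e^{\pi ky}-1)}\leq\frac{\pi}{6y}.$$
So \eqref{eq:lambda} gives $\log|\lambda(z)|\leq f(\im z)$, where
$$f(y)=\log16-\pi y+\frac{4\pi}{3y}.$$
We have $f(y)<0$ for $y\geq2$. If $y_iy_j>4$, then $y_i+y_j>4$ and
$$f(y_i)+f(y_j)=2\log16-\pi(y_i+y_j)\Big(1-\frac4{3y_iy_j}\Big)<2\log16-\frac{8\pi}3<0.$$
A point of $B$ has at most one coordinate that is $\leq2$. Hence, on $W$, every product of two or more of the $\lambda(z_j)$ with distinct indices has modulus less than $1$. By \eqref{eq:moduli}, $\Lambda(W)\subset\M_{0,n}$.

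As $W$ is simply connected, $\Lambda|_W$ has a lift $\iota:W\to\Tei$. The map $F\circ\iota$ lifts $\Lambda|_W$ to $\HP^d$, so it is the restriction of a deck transformation. Therefore $\iota$ is injective and open.
\end{proof}

\subsection{Estimating the Bergman kernel}

\begin{Proposition}\label{prop:bergman}
If $y_j\geq4$ for all $j$, then
$$0\leq v(z)\leq C\sum_{i<j}\frac{\log(y_iy_j)}{y_iy_j}.$$
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:tube}, $v\leq\log(K_W/K_0)\leq K_W/K_0-1$. The Bergman kernel of a tube is given by the Fourier--Laplace formula \cite{Saitoh}
$$K_W(z)=\frac1{(2\pi)^d}\int_{\R^d}\frac{e^{-2\xi\cdot y}}{I(\xi)}\,d\xi,\qquad I(\xi)=\int_Be^{-2\xi\cdot a}\,da.$$
Since $B$ contains $(2,\infty)^d$, we have $I(\xi)=\infty$ unless all $\xi_j>0$. For $\xi\in\R_+^d$ put $P(\xi)=I(\xi)\prod_j2\xi_j$. Then
\begin{equation}\label{eq:laplace}
\frac{K_W}{K_0}-1=\int_{\R_+^d}\frac{1-P(\xi)}{P(\xi)}\prod_l4y_l^2\,\xi_l\,e^{-2y_l\xi_l}\,d\xi,
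\end{equation}
because the product in the integrand has integral $1$.

The number $P(\xi)$ is the probability that $(E_1/2\xi_1,\dots,E_d/2\xi_d)\in B$, where the $E_j$ are independent exponential variables of mean $1$. The inclusion $(2,\infty)^d\subset B$ gives
$$P(\xi)\geq e^{-4\sum\xi_l}.$$
For any $\epsilon>0$,
$$\operatorname{Prob}(E_iE_j\leq\epsilon)\leq\int_0^\infty e^{-a}\min(1,\epsilon/a)\,da\leq\epsilon\,(2+|\log\epsilon|).$$
Thus, with $\epsilon_{ij}=16\xi_i\xi_j$,
$$1-P(\xi)\leq\sum_{i<j}\epsilon_{ij}\,(2+|\log\epsilon_{ij}|).$$

Insert these bounds in \eqref{eq:laplace}. As $y_l\geq4$, we have $e^{4\xi_l-2y_l\xi_l}\leq e^{-y_l\xi_l}$. The substitution $\eta_l=y_l\xi_l$ then shows that \eqref{eq:laplace} is at most
$$\sum_{i<j}\int_{\R_+^d}\frac{16\eta_i\eta_j}{y_iy_j}\Big(2+|\log(16\eta_i\eta_j)|+\log(y_iy_j)\Big)\prod_l4\eta_le^{-\eta_l}\,d\eta.$$
This has the required form.
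\end{proof}

\subsection{Estimating the K\"ahler--Einstein volume form}
Let
$$W'=\{z\in\HP^d:\ y_iy_j\geq16\text{ for all }i\neq j\}\subset W.$$

\begin{Proposition}\label{prop:upper}
On $W'$ we have $u\leq C\sum_{i<j}(y_iy_j)^{-\alpha}$.
\end{Proposition}

\begin{proof}
For $z\in W'$, the polydisk $\{z':\im z_j'>y_j/2\text{ for all }j\}$ lies in $W$. Its K\"ahler--Einstein volume form at $z$ is $4^dK_0(z)$. By Lemma \ref{lem:tube} and \eqref{eq:schwarz}, $u\leq d\log4$ on $W'$.

Put
$$w=16^\alpha d\log4\cdot\sum_{i<j}(y_iy_j)^{-\alpha},\qquad\psi=\sum_j\big(y_j+y_j^{-1}\big).$$
Then $\Delta_0w=(\alpha^2+\alpha)w=w$ and $\Delta_0\psi\leq\psi$. Also $u\leq w$ on the boundary of $W'$ in $\HP^d$.

For $\epsilon>0$, the function $f=u-w-\epsilon\psi$ tends to $-\infty$ at infinity in $W'/(2\Z)^d$, and it is negative on the boundary. By \eqref{eq:ineq} it satisfies $\Delta_0f\geq f$, so it has no positive interior maximum. Hence $f\leq0$. Let $\epsilon\to0$.
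\end{proof}

\begin{Proposition}\label{prop:lower}
For every $\beta>\alpha$ and $M\geq1$ there is $c>0$ such that
$$u(z)\geq c\,(y_1y_2)^{-\beta}$$
for all $z\in W'$ with $M^{-1}\leq y_1/y_2\leq M$.
\end{Proposition}

\begin{proof}
By \eqref{eq:moduli}, $\M_{0,n}\subset\M_{0,5}\times(\M_{0,4})^{d-2}$. Applying \eqref{eq:schwarz} to this inclusion shows that $u(z)$ is at least the corresponding function for $n=5$, evaluated at $(z_1,z_2)$. So we may assume $d=2$.

Put $r=\log(y_1y_2)$ and $\theta=\log(y_1/y_2)$. On functions of $(r,\theta)$,
$$\Delta_0=\partial_r^2-\partial_r+\partial_\theta^2.$$
Choose $\kappa>0$ so small that $\kappa\log M\leq\pi/4$ and
$$c_0:=\min\big(\beta^2+\beta-1-2\kappa^2,\ 2\kappa^2\big)>0.$$
On the region
$$\Sigma=\{z:\ r\geq\log16,\ |\theta|\leq\pi/(2\kappa)\}\subset W'$$
consider the functions $E=\epsilon e^{-\beta r}$ and $w=E\cos^2\kappa\theta$, where $0<\epsilon<1$. We compute
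$$\Delta_0w-w=E\big[(\beta^2+\beta-1-2\kappa^2)\cos^2\kappa\theta+2\kappa^2\sin^2\kappa\theta\big]\geq c_0E.$$

In the $h_0$-orthonormal frame $\sqrt2\,y_j\partial_j$, the form $\ddb w$ has the matrix
$$H_{jk}=\tfrac12\,y_jy_k\,\frac{\partial^2w}{\partial y_j\partial y_k}.$$
Its trace is $\Delta_0w$, and $|H_{jk}|\leq CE$ with $C$ independent of $\epsilon$. Note that $0\leq w\leq E\leq\epsilon$. So for small $\epsilon$ the matrix $\mathrm{Id}+H$ is positive definite, and
\begin{equation}\label{eq:sub}
\det(\mathrm{Id}+H)\geq1+w+c_0E-2C^2E^2\geq1+w+w^2\geq e^w.
\end{equation}

The side $r=\log16$ of $\Sigma$ is compact modulo $(2\Z)^2$, and $u>0$ by Lemma \ref{lem:positive}. After decreasing $\epsilon$, we have $u\geq w$ on this side. On the other two sides $w=0<u$. Moreover $u-w\geq-E$, and $E\to0$ as $r\to\infty$.

If $u-w$ were negative somewhere on $\Sigma$, it would therefore attain a negative minimum at an interior point. There $h_0+\ddb u\geq h_0+\ddb w>0$. By \eqref{eq:MA} and \eqref{eq:sub}, this gives $e^u\geq e^w$ at that point, a contradiction. So $u\geq w$ on $\Sigma$. For $|\theta|\leq\log M$ we have $\cos^2\kappa\theta\geq1/2$, and we may take $c=\epsilon/2$.
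\end{proof}

\subsection{Proof of Theorem \ref{thm:staircase}}
Suppose $t\leq\im\zeta_j\leq Lt$ for all $j$, with $t$ large. By Lemma \ref{lem:linear}, the surface $\mathcal E^\phi(\zeta)$ is represented by a point $z$ with $t/C\leq y_j\leq Ct$ for all $j$. In particular $z\in W'$ and all $y_j\geq4$.

Fix $\beta$ with $\alpha<\beta<1$. Propositions \ref{prop:bergman}, \ref{prop:upper} and \ref{prop:lower} give
$$c\,t^{-2\beta}-C\,t^{-2}\log t\ \leq\ u(z)-v(z)\ \leq\ C\,t^{-2\alpha},$$
with $c>0$ depending on $\beta$, $L$ and $\phi$. Since $\beta<1$, the left side is at least $\frac c2t^{-2\beta}$ for large $t$. As $\beta$ can be taken arbitrarily close to $\alpha$,
$$\log\frac VK\big(\mathcal E^\phi(\zeta)\big)=u(z)-v(z)=t^{-2\alpha+o(1)}=t^{\,1-\sqrt5+o(1)}.$$
This proves Theorem \ref{thm:staircase}, and with it Theorems \ref{thm:main} and \ref{thm:scalar}. \qed

\begin{Remark}
The rate in Theorem \ref{thm:staircase} is established here for $\Tei_{0,n}$, and hence for $\Tei_{1,2}$ and $\Tei_{2,0}$. We do not claim it for other $(g,n)$, and we do not compute the constant $\delta$ in Theorem \ref{thm:scalar}.
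\end{Remark}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. V. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.

\bibitem{AANZ} P. Apisa, J. Aygun, D. Novikov and A. Zimmer, \emph{The converse of Kra's theorem}, arXiv:2611.35276.

\bibitem{Berndtsson} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

\bibitem{BL} B. Berndtsson and L. Lempert, \emph{A proof of the Ohsawa--Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016).

\bibitem{BE} L. Bers and L. Ehrenpreis, \emph{Holomorphic convexity of Teichm\"uller spaces}, Bull. Amer. Math. Soc. 70 (1964).

\bibitem{Blocki} Z. B\l ocki, \emph{A lower bound for the Bergman kernel and the Bourgain--Milman inequality}, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{Chen} B.-Y. Chen, \emph{Equivalence of the Bergman and Teichm\"uller metrics on Teichm\"uller spaces}, arXiv:math/0403130.

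\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{Earle} C. J. Earle, \emph{On the Carath\'eodory metric in Teichm\"uller spaces}, Ann. of Math. Studies 79, Princeton, 1974.

\bibitem{EK} C. J. Earle and I. Kra, \emph{On isometries between Teichm\"uller spaces}, Duke Math. J. 41 (1974).

\bibitem{EG} P. Ebenfelt and S. Ganguly, \emph{Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains}, arXiv:2610.04590.

\bibitem{FW} S. Fu and B. Wong, \emph{On strictly pseudoconvex domains with K\"ahler--Einstein Bergman metrics}, Math. Res. Lett. 4 (1997).

\bibitem{GM} D. Gekhtman and V. Markovic, \emph{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}, J. Anal. Math. 140 (2020).

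\bibitem{GS} S. Gupta and H. Seshadri, \emph{On domains biholomorphic to Teichm\"uller spaces}, Int. Math. Res. Not. (2020).

\bibitem{Hahn} K. T. Hahn, \emph{On completeness of the Bergman metric and its subordinate metric}, Proc. Nat. Acad. Sci. USA 73 (1976).

\bibitem{HHL} C.-Y. Hsiao, X. Huang and X. Li, \emph{Localization of Bergman kernels and the Cheng--Yau conjecture on real analytic pseudoconvex domains}, arXiv:2604.05542.

\bibitem{HM} G. Hu and H. Miyachi, \emph{Estimates of the Bergman kernel on Teichm\"uller space}, arXiv:2008.06818.

\bibitem{HX} X. Huang and M. Xiao, \emph{Bergman--Einstein metrics, a generalization of Kerner's theorem and Stein spaces with spherical boundaries}, J. Reine Angew. Math. 770 (2021).

\bibitem{HK} J. H. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).

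\bibitem{KY} K.-T. Kim and J. Yu, \emph{Boundary behavior of the Bergman curvature in strictly pseudoconvex polyhedral domains}, Pacific J. Math. 176 (1996).

\bibitem{Krushkal} S. L. Krushkal, \emph{The Green function of Teichm\"uller spaces with applications}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{LL} X. Li and T. Liu, \emph{CSC Bergman metrics are Einstein on pseudoconvex domains}, arXiv:2609.24853.

\bibitem{LS} K. Lin and W. Su, \emph{The Carath\'eodory metric on Teichm\"uller space of genus two surface}, arXiv:2602.09751.

\bibitem{LM} Y. Lin and V. Markovic, \emph{Carath\'eodory's metric on Teichm\"uller spaces}, arXiv:2603.21037.

\bibitem{LSY} K. Liu, X. Sun and S.-T. Yau, \emph{Canonical metrics on the moduli space of Riemann surfaces I, II}, J. Differential Geom. 68 (2004) and 69 (2005).

\bibitem{Markovic} V. Markovic, \emph{Carath\'eodory's metrics on Teichm\"uller spaces and $L$-shaped pillowcases}, Duke Math. J. 167 (2018).

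\bibitem{Minsky} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem{Miyachi} H. Miyachi, \emph{Pluripotential theory on Teichm\"uller space I: Pluricomplex Green function}, Conform. Geom. Dyn. 23 (2019).

\bibitem{MY} N. Mok and S.-T. Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. 39, Amer. Math. Soc., 1983.

\bibitem{Mossa} R. Mossa, \emph{Bergman--Einstein rigidity for Hartogs domains over bounded homogeneous domains}, arXiv:2604.15880.

\bibitem{NS} S. Nemirovski and R. Shafikov, \emph{Conjectures of Cheng and Ramadanov}, Russian Math. Surveys 61 (2006).

\bibitem{Ramadanov} I. Ramadanov, \emph{Sur une propri\'et\'e de la fonction de Bergman}, C. R. Acad. Bulgare Sci. 20 (1967).

\bibitem{RZ} F. Rochon and Z. Zhang, \emph{Asymptotics of complete K\"ahler metrics of finite volume on quasiprojective manifolds}, Adv. Math. 231 (2012).

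\bibitem{Royden} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies 66, Princeton, 1971.

\bibitem{Saitoh} S. Saitoh, \emph{Fourier--Laplace transforms and the Bergman spaces}, Proc. Amer. Math. Soc. 102 (1988).

\bibitem{SX} N. Savale and M. Xiao, \emph{K\"ahler--Einstein Bergman metrics on pseudoconvex domains of dimension two}, arXiv:2309.10595.

\bibitem{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976).

\bibitem{Wolpert} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\bibitem{YauSchwarz} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).

\bibitem{YauProblems} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Studies 102, Princeton, 1982.

\bibitem{Yeung} S.-K. Yeung, \emph{Quasi-isometry of metrics on Teichm\"uller spaces}, Int. Math. Res. Not. (2005).

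\bibitem{Yuan} Y. Yuan, \emph{Yau's conjecture on smooth Reinhardt domains}, arXiv:2608.23089.

\end{thebibliography}

\end{document}
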